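\documentclass[11pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{claim}[theorem]{Claim}

\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\SO}{SO}
\newcommand{\Si}{\Sigma}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H^2}
\newcommand{\T}{\mathcal T}
\newcommand{\Rep}{\mathcal R}
\newcommand{\what}{\widehat}
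\newcommand{\wtil}{\widetilde}
\newcommand{\ep}{\epsilon}
\newcommand{\p}[1]{\bigskip\noindent\textbf{#1.}}

\title{Stable Nielsen realization for surfaces and circle bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By a theorem of Markovic, the mapping class group $\Mod(\Si_g)$ of a closed hyperbolic surface cannot be realized by homeomorphisms of $\Si_g$. We prove that it can be realized by homeomorphisms of the compact manifold $\Si_g\times D^{6g-6}$. Hence every oriented $\Si_g$-bundle is fiber homotopy equivalent to a flat bundle of compact manifolds. For a circle bundle $X\to\Si_g$, we show that $\Mod(\Si_g)$ is realized on $X\times D^{6g-6}$ exactly when $2g-2$ divides the Euler number. Linear growth of the dimension is necessary: there is no realization on a compact manifold homotopy equivalent to $\Si_g$ of dimension less than $\lfloor g/2\rfloor-3$.
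\end{abstract}

\maketitle

\section{Introduction}

Fix a closed oriented surface $\Si_g$ with $g\ge2$, and write $X_{g,e}$ for the oriented circle bundle over it whose Euler number is $e$. Let $Y$ be $\Si_g$ or $X_{g,e}$, and let $M$ be a compact topological manifold, possibly with boundary, equipped with a homotopy equivalence to $Y$. The quotient of $\pi_1(M)$ by its center is $\pi_1(\Si_g)$. Let $\Homeo^+(M)$ consist of the homeomorphisms that fix this center and whose outer action on the quotient lies in $\Mod(\Si_g)<\Out(\pi_1\Si_g)$. We study the homomorphism
\[\pi_M:\Homeo^+(M)\to\Mod(\Si_g).\]

For $M=\Si_g$, the splitting of $\pi_M$ is the subject of the Nielsen realization problem. Kerckhoff \cite{Ker} proved that $\pi_M$ splits over finite subgroups. Morita \cite{Mor} showed that in large genus the whole group does not lift to diffeomorphisms, and Markovic \cite{Mar} showed that it does not lift to homeomorphisms; see \cite{MaS,CS} for all $g\ge2$. For $M=X_{g,e}$ there is a splitting when $M$ is the unit tangent bundle \cite[\S1]{Sou}. Chen--Tshishiku \cite{CT} proved that $\Mod(\Si_g)$ lifts to the mapping class group of $X_{g,e}$ if and only if $2g-2$ divides $e$. Al Beaini--Chen--Tshishiku \cite{ACT} then showed that this algebraic condition is not enough: $\pi_M$ has no splitting when $g=4k-1$ and $e$ is a multiple of $(2g-2)2p$ for an odd prime $p$ dividing $k$.

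The proofs of Markovic's theorem and of \cite{ACT} depend on the dimension being $2$ or $3$. They do not tell us whether the obstruction belongs to the homotopy type of $Y$ or only reflects a lack of room.

\begin{problem}\label{prob:main}
Is there a compact manifold $M\simeq Y$ for which $\pi_M$ splits? If so, how large must its dimension be?
\end{problem}

The difficulty lies in compactness. Indeed, $\Mod(\Si_g)$ acts on the universal curve over Teichm\"uller space, which is homeomorphic to $\Si_g\times\R^{6g-6}$. Thurston's compactification of Teichm\"uller space does not compactify the universal curve, since at infinity the hyperbolic planes degenerate to trees on which the surface group does not act properly. Our main result is that an equivariant compactification exists nonetheless.

\begin{mainthm}\label{thm:A}
Let $g\ge2$, and let $Y$ be either $\Si_g$ or $X_{g,e}$ with $e$ divisible by $2g-2$. For every $n\ge6g-6$, the surjection
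\[\Homeo^+(Y\times D^n)\to\Mod(\Si_g)\]
splits.
\end{mainthm}

For $Y=\Si_g$ and $n=6g-6$, the action on the interior is the usual action on the universal curve. Restricting to the boundary gives realizations on the closed manifolds $Y\times S^n$ for all $n\ge6g-7$. The second theorem shows that the dimension in Theorem \ref{thm:A} has the correct order of growth.

\begin{mainthm}\label{thm:B}
Let $Y$ be either $\Si_g$ or $X_{g,e}$ with $e$ divisible by $4g-4$. If $M\simeq Y$ is a compact manifold and $\pi_M$ splits, then
\[\dim M\ge\lfloor g/2\rfloor-3.\]
\end{mainthm}

For example, the least $n$ for which $\Mod(\Si_g)$ lifts to $\Homeo^+(\Si_g\times D^n)$ satisfies
\[\lfloor g/2\rfloor-5\le n\le 6g-6.\]
The case $M=Y$ of Theorem \ref{thm:B} contains Markovic's theorem for $g\ge12$, and it contains the main theorem of \cite{ACT} except when $g=11$.

A splitting for $X_{g,e}\times D^n$ gives a lift of $\Mod(\Si_g)$ to $\Out(\pi_1X_{g,e})$, and hence to the mapping class group of $X_{g,e}$ by \cite{Wal}. Theorem \ref{thm:A} and \cite[Cor.\ 1.3]{CT} therefore settle the stable form of \cite[Problem 1.1]{ACT} for every genus and Euler number.

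\begin{corollary}
For $g\ge2$ and $n\ge 6g-6$, the surjection $\Homeo^+(X_{g,e}\times D^n)\to\Mod(\Si_g)$ splits if and only if $2g-2$ divides $e$.
\end{corollary}

Theorem \ref{thm:A} also applies to the flatness problem. A bundle over $B$ with fiber $M$ is \emph{flat} if it is associated to a homomorphism $\pi_1(B)\to\Homeo(M)$. Since $\Si_g$ is aspherical with centerless fundamental group, a fibration with homotopy fiber $\Si_g$ is determined up to fiber homotopy equivalence by its monodromy in $\Out(\pi_1\Si_g)$. Composing the monodromy with the splitting of Theorem \ref{thm:A} gives the following.

\begin{corollary}
For $g\ge2$, every oriented $\Si_g$-bundle over a CW complex is fiber homotopy equivalent to a flat bundle with fiber $\Si_g\times D^{6g-6}$.
\end{corollary}

The analogous statement for circle bundles is false. By Hirsch--Thurston \cite{HT}, a circle bundle over the torus with nonzero Euler number is not fiber homotopy equivalent to any flat bundle with compact fiber.

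\p{Short proof sketch of Theorem \ref{thm:A}} Let $V\cong Y\times\R^{6g-6}$ be the universal family over Teichm\"uller space. It is the quotient of a semialgebraic set by the infinite group $\pi_1(\Si_g)$. We find a semialgebraic fundamental set whose image under any mapping class meets only finitely many of its translates, uniformly over all of Teichm\"uller space. It follows that $V$ is itself a semialgebraic set on which $\Mod(\Si_g)$ acts semialgebraically. The action then extends to an inverse limit of semialgebraic compactifications of $V$. We arrange that each of these is homeomorphic to $Y\times D^{6g-6}$, and theorems of Siebenmann and Brown show that the limit is as well.

The inverse limit is modeled on the real spectrum compactifications of Brumfiel \cite{Bru} and Burger--Iozzi--Parreau--Pozzetti \cite{BIPP}. A different way of obtaining actions on compact manifolds from compactifications appears in Farrell--Lafont \cite{FL}.

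\p{Short proof sketch of Theorem \ref{thm:B}} Following \cite{CS,ACT}, we lift the action to a cover and find a fixed point of a torsion element. We then apply the global shadowing method of Franks, Handel and Fathi \cite{Fra,Han,Fat} to about $g/2$ partial pseudo-Anosov classes. This gives real-valued functions on the cover, together with commuting homeomorphisms each of which changes only one of the functions. A pigeonhole argument in homology shows that each function accounts for one dimension.

\p{Other questions} Our methods leave a gap between the two bounds, and they give no smoothness at the boundary.

\begin{question}
Is $6g-6$ the least $n$ for which $\Homeo^+(\Si_g\times D^n)\to\Mod(\Si_g)$ splits? Does $\Diff^+(\Si_g\times D^n)\to\Mod(\Si_g)$ split for any $n$?
\end{question}

\begin{question}
For $k\ge3$, is $\Out(F_k)$ realized by homeomorphisms of some compact manifold with fundamental group $F_k$?
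\end{question}

\section{Proof of Theorem \ref{thm:A}}

Write $\Si=\Si_g$ and $\Pi=\pi_1(\Si,*)$. We regard the pointed mapping class group $\Mod(\Si,*)$ as the group of automorphisms of $\Pi$ lying over $\Mod(\Si)$, and $\Pi$ as its subgroup of inner automorphisms. Fix a reference hyperbolic structure on $\Si$. Then $\Pi$ acts on the Poincar\'e disk $\HH$, and its action on $S^1=\partial\HH$ extends to $\Mod(\Si,*)$; see \cite[Ch.\ 8]{FM}. We use the basic properties of semialgebraic sets from \cite[Ch.\ 2]{BCR} without comment.

\subsection{Step 1: the universal family}

Let $G=\Isom^+(\HH)$, viewed as the identity component of the matrix group $\SO(2,1)$, and let $\SO(2)<G$ be the stabilizer of the origin. Let $\Rep\subset\Hom(\Pi,G)\subset\R^{18g}$ be the connected component containing the reference holonomy. It is a closed semialgebraic set and a smooth submanifold. It consists of discrete faithful representations, and conjugation makes it a principal $G$-bundle over the Teichm\"uller space $\T\cong\R^{6g-6}$; see \cite{Gol}.

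Each $\rho\in\Rep$ has a boundary map $\xi_\rho$. This is the orientation-preserving homeomorphism of $S^1$ that sends the attracting fixed point $\gamma^+$ of each nontrivial $\gamma\in\Pi$ to $\rho(\gamma)^+$. The group $\Mod(\Si,*)$ acts on $\Rep$ by the polynomial maps $\phi\rho=\rho\circ\phi^{-1}$, and
\begin{equation}\label{eqn:xi}
\xi_{\phi\rho}=\xi_\rho\circ\phi^{-1}.
\end{equation}

If $Y=\Si$, let $O$ be a point. If $Y=X_{g,e}$, write $e=k(2g-2)$ and let $O\subset\R^2$ be the unit circle, with $\SO(2)$ acting through its $k$-th power. Define
\[\what V=(\Rep\times O)/\SO(2)\qquad\text{and}\qquad V=\what V/\Pi.\]
Then $\Mod(\Si,*)$ acts on $\what V$ and $\Mod(\Si)$ acts on $V$. If the fiber of $\Rep\to\T$ through $\rho$ is parametrized by $b\mapsto b^{-1}\rho b$, then $\gamma\in\Pi$ acts on it by $b\mapsto\rho(\gamma)b$. So $V\to\T$ is a smooth bundle with fiber $\big(\rho(\Pi)\backslash G\times O\big)/\SO(2)\cong Y$, and it is trivial because $\T$ is contractible.

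By construction, $\Mod(\Si)$ induces its standard outer action on the deck group $\Pi$ of $\what V\to V$. When $O$ is a circle, the action commutes with the rotations of $O$, so it fixes the center of $\pi_1(V)$. Our goal is to extend this action to a compact manifold with interior $V$.

\subsection{Step 2: a uniform fundamental set}

\begin{proposition}\label{prop:fundamental}
There is an open, semialgebraic, $\SO(2)$-invariant set $U_0\subset\Rep$ such that
\begin{enumerate}[(i)]
\item the translates $\gamma U_0$ with $\gamma\in\Pi$ cover $\Rep$;
\item for each $\phi\in\Mod(\Si,*)$, only finitely many $\gamma\in\Pi$ satisfy $\gamma U_0\cap\phi U_0\ne\emptyset$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $\rho\in\Rep$, let $m_\rho$ be the pullback of the normalized Lebesgue measure on $S^1$ under $\xi_\rho$. It has full support and no atoms, and it is unchanged when $\rho$ is conjugated by a rotation. By \eqref{eqn:xi} we have $m_{\phi\rho}(\phi J)=m_\rho(J)$ for every arc $J$.

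Choose a compact set $C\subset\HH$ whose translates under the reference action cover $\HH$. Choose a finite cover $\mathcal J$ of $S^1$ by open arcs, each of which subtends an angle less than $\pi/2$ at every point of $C$. Since attracting fixed points are dense, we may assume that each arc has the form $(\gamma^+,\eta^+)$ with $\gamma,\eta\in\Pi$. Set
\[U_0=\{\rho\in\Rep: m_\rho(J)<\tfrac12\text{ for all }J\in\mathcal J\}.\]
The condition for $J=(\gamma^+,\eta^+)$ says that the counterclockwise arc from $\rho(\gamma)^+$ to $\rho(\eta)^+$ is shorter than a semicircle. The attracting fixed point of a hyperbolic isometry is a continuous semialgebraic function of the isometry. Hence $U_0$ is open and semialgebraic, and it is clearly $\SO(2)$-invariant. Note that
\[\phi U_0=\{\rho\in\Rep: m_\rho(\phi J)<\tfrac12\text{ for all }J\in\mathcal J\}.\]

(i) Fix $\rho$. We first find a center for $m_\rho$, in the spirit of the conformal barycenter \cite{DE}. For $t\in\R$ and $j\in\Z/4\Z$, put $x_j(t)=\xi_\rho^{-1}(e^{i(t+j\pi/2)})$. These four points cut $S^1$ into arcs of $m_\rho$-measure $\frac14$. Let $o(t)$ be the intersection of the geodesics $x_0(t)x_2(t)$ and $x_1(t)x_3(t)$, and let $\theta(t)$ be the angle subtended at $o(t)$ by the arc $(x_0(t),x_1(t))$. The function $\theta$ is continuous and $\theta(\pi/2)=\pi-\theta(0)$, so $\theta(t)=\pi/2$ for some $t$. For this $t$, all four arcs subtend a right angle at $o=o(t)$.

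An arc that subtends an angle less than $\pi/2$ at $o$ lies in the union of two adjacent arcs among the four, and it omits an open subset of that union. So it has measure less than $\frac12$. If $o\in\gamma C$, this applies to $\gamma J$ for every $J\in\mathcal J$. Thus $\rho\in\gamma U_0$.

(ii) Suppose that $\gamma_nU_0$ meets $\phi U_0$ for a sequence of distinct $\gamma_n\in\Pi$. Since $\Pi$ is discrete in $G$, after passing to a subsequence there are $a,b\in S^1$ such that $\gamma_n\to a$ uniformly on compact subsets of $S^1\setminus\{b\}$. Choose $J,J'\in\mathcal J$ with $b\in J$ and $a\in\phi J'$. For large $n$ we have $\gamma_n(S^1\setminus J)\subset\phi J'$, so $\gamma_nJ\cup\phi J'=S^1$. No probability measure gives both of these arcs measure less than $\frac12$, a contradiction.
\end{proof}

\subsection{Step 3: the quotient is semialgebraic}

The traces of finitely many suitably chosen elements of $\Pi$ define a proper embedding $\tau$ of $\T$ in a Euclidean space; see \cite[\S10.7]{FM}. We use the same letter for the pullback of $\tau$ to any space over $\T$. On $\Rep$ it is a polynomial map, and on $V$ it is proper.

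\begin{proposition}\label{prop:semialgebraic}
There is a homeomorphism from $V$ to a closed semialgebraic subset of a Euclidean space under which $\tau$ and all elements of $\Mod(\Si)$ become semialgebraic maps.
\end{proposition}

\begin{proof}
The group $\SO(2)$ acts linearly on a vector space containing $\Rep\times O$. A finite generating set for the invariant polynomials gives a proper map that separates orbits. This identifies $\what V$ with a closed semialgebraic subset of some $\R^a$, on which $\tau$ and the elements of $\Mod(\Si,*)$ are semialgebraic.

Let $U\subset\what V$ be the image of $U_0\times O$. It is open and semialgebraic, and it has properties (i) and (ii) of Proposition \ref{prop:fundamental}. Let $\chi(v)$ be the Euclidean distance from $v\in\what V$ to $\what V\setminus U$. This function is continuous and semialgebraic, and it is positive exactly on $U$. For $v\in\what V$ consider the measure
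\[\nu_v=\sum_{\gamma\in\Pi}\chi(\gamma v)\,\delta_{\gamma v}\]
on $\R^a$. By (i) it is nonzero, and by (ii) it has at most $s$ atoms, where $s$ does not depend on $v$. We have $\nu_v=\nu_w$ if and only if $v$ and $w$ lie in the same $\Pi$-orbit. Let $\Phi(v)$ be the list of moments
\begin{equation}\label{eqn:moments}
\int x^\beta\,d\nu_v=\sum_{\gamma\in\Pi}\chi(\gamma v)\,(\gamma v)^\beta,\qquad|\beta|\le2s.
\end{equation}
Every function on a set of at most $2s$ points is the restriction of a polynomial of degree at most $2s$. So $\Phi(v)=\Phi(w)$ if and only if $\nu_v=\nu_w$.

Fix $\phi\in\Mod(\Si,*)$. By (ii), all but finitely many terms of \eqref{eqn:moments} vanish identically on $\phi U$. Hence $\Phi$ is continuous and semialgebraic on $\phi U$. In particular $\Phi$ is continuous on $\what V$.

The map $\Psi=(\Phi,\tau)$ therefore induces a proper continuous injection on $V$, which is a homeomorphism onto a closed set. This set equals $\Psi(U)$, so it is semialgebraic. The map $\tau$ becomes a coordinate projection. Finally, the graph of the homeomorphism induced by $\phi$ is
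\[\{(\Psi(v),\Psi(\phi v)):v\in U\},\]
which is semialgebraic because $\Psi$ is semialgebraic on both $U$ and $\phi U$.
\end{proof}

From now on we identify $V$ with this semialgebraic set.

\subsection{Step 4: manifold compactifications}

By a \emph{compactification} we mean a compact semialgebraic set $K$ together with a semialgebraic embedding $V\to K$ with dense image. We say that $K$ is \emph{good} if it is homeomorphic to $Y\times D^{6g-6}$ and the image of $V$ is its interior. We say that $K$ \emph{dominates} $K'$ if the identity of $V$ extends to a continuous map $K\to K'$. Such a map is surjective and takes $K\setminus V$ onto $K'\setminus V$, as for any Hausdorff compactifications.

\begin{proposition}\label{prop:good}
Every compactification is dominated by a good one.
\end{proposition}

\begin{proof}
Put $r=1+|\tau|^2$. This is a smooth proper function on $\T$ and on $V$. It has the same critical values as the polynomial $r$ on the smooth semialgebraic set $\Rep$. These values form a semialgebraic set of measure zero, hence a finite set. For large $t$, it follows that $\T_t=\{r\le t\}\subset\T$ is a compact smooth manifold and that $\T$ is obtained from it by attaching an open collar. Thus $\T_t$ is contractible, and its boundary is simply connected because $\R^{6g-6}$ is simply connected at infinity. As $6g-6\ge6$, the $h$-cobordism theorem shows that $\T_t$ is a disk. So for large $t$ the set $V_t=\{r\le t\}\subset V$ is homeomorphic to $Y\times D^{6g-6}$, with boundary $\{r=t\}$.

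Now let $K'$ be a compactification. The function $u=1/r$ extends by zero to a continuous semialgebraic function on $K'$, whose zero set is $K'\setminus V$. A continuous semialgebraic function on a compact semialgebraic set can be triangulated \cite[Thm.\ 4.5]{Cos}, \cite[Ch.\ II]{Shi}. That is, after a semialgebraic homeomorphism we may assume that $K'$ is a finite simplicial complex and that $u$ is affine on each simplex. Choose $\ep>0$ such that $t=1/\ep$ is large in the above sense and $2\ep$ is less than every positive value of $u$ at a vertex.

Suppose that $0<u(x)\le2\ep$. The smallest simplex containing $x$ is the join of a face on which $u=0$ and a face on which $u>2\ep$. So $x$ lies on a unique segment from a point $x_0$ of the first face to a point of the second. The point $x_0$ is a continuous semialgebraic function of $x$. Define $c:\{u\ge\ep\}\to K'$ to be the identity on $\{u\ge2\ep\}$, and set
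\[c(x)=x_0+2\Big(1-\frac{\ep}{u(x)}\Big)(x-x_0)\qquad\text{if }\ep\le u(x)\le2\ep.\]
On each of the segments above, $c$ stretches the part where $\ep\le u\le2\ep$ affinely onto the part where $0\le u\le2\ep$. Thus $c$ is continuous and semialgebraic, and it restricts to a homeomorphism from $\{u>\ep\}$ to $\{u>0\}=V$. Take $K=\{u\ge\ep\}=V_t$, and embed $V$ in $K$ by the inverse of this homeomorphism. Then $K$ is good and dominates $K'$ by means of $c$.
\end{proof}

A map between compact metric spaces is a \emph{near-homeomorphism} if it is a uniform limit of homeomorphisms. A nonempty compact subset of an absolute neighborhood retract is \emph{cell-like} if it contracts to a point in each of its neighborhoods. This property does not depend on the ambient space \cite{Lac}. A map is cell-like if all its point preimages are. We need two classical results.

\begin{theorem}[Siebenmann \cite{Sie}]\label{thm:siebenmann}
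Let $p:K\to K'$ be a cell-like map between compact topological manifolds of the same dimension $d\ge6$. Suppose that $p^{-1}(\partial K')=\partial K$, so that $p$ restricts to a cell-like map $\partial K\to\partial K'$. Then $p$ is a near-homeomorphism.
\end{theorem}

\begin{theorem}[Brown \cite{Bro}; see also \cite{Anc}]\label{thm:brown}
If $K_1\leftarrow K_2\leftarrow\cdots$ is a sequence of near-homeomorphisms between compact metric spaces, then each projection $\varprojlim K_i\to K_j$ is a near-homeomorphism.
\end{theorem}

\begin{lemma}\label{lem:near}
If $K$ and $K'$ are good and $p:K\to K'$ is a continuous extension of the identity of $V$, then $p$ is a near-homeomorphism.
\end{lemma}

\begin{proof}
We have $p^{-1}(\partial K')=\partial K$, and each interior point has a single preimage. Let $y\in\partial K'$ and let $B$ be an open half-ball around $y$. Then $p^{-1}(B)$ is a manifold whose interior is the open ball $B\cap V$. A manifold is homotopy equivalent to its interior, so $p^{-1}(B)$ is contractible. By compactness, every neighborhood of $p^{-1}(y)$ contains a set of this form. Hence $p$ is cell-like, and Theorem \ref{thm:siebenmann} applies because $\dim K\ge8$.
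\end{proof}

\subsection{Step 5: conclusion}

Let $S$ be a finite symmetric generating set of $\Mod(\Si)$ that contains the identity. We construct good compactifications $K_1,K_2,\ldots$ inductively. The one-point compactification of $V$ is semialgebraic, so Proposition \ref{prop:good} provides $K_1$. Given $K_i$, consider
\[V\to(K_i)^S,\qquad v\mapsto(sv)_{s\in S}.\]
This is an embedding, and it is semialgebraic by Proposition \ref{prop:semialgebraic}. The closure of its image is therefore a compactification. Let $K_{i+1}$ be a good compactification that dominates it. Then every $s\in S$ extends to a continuous map $s_i:K_{i+1}\to K_i$. Write $p_i$ for the extension of the identity, and set
\[\overline V=\varprojlim\,(K_i,p_i).\]
By Lemma \ref{lem:near} and Theorem \ref{thm:brown}, the projections $P_i:\overline V\to K_i$ are near-homeomorphisms. In particular $\overline V$ is homeomorphic to $Y\times D^{6g-6}$.

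The space $V=P_i^{-1}(V)$ is a dense open subset of $\overline V$, and we claim that it is the interior. It is contained in the interior because it is a manifold without boundary. Conversely, a near-homeomorphism maps boundary onto boundary. So a point $x\notin V$ satisfies $P_i(x)\in\partial K_i=P_i(\partial\overline V)$ for every $i$, which forces $x$ to lie in the closed set $\partial\overline V$.

For $s\in S$ we have $p_is_{i+1}=s_ip_{i+1}$, since the two sides agree on $V$. Therefore $(x_i)_i\mapsto(s_i(x_{i+1}))_i$ is a continuous self-map of $\overline V$ extending $s$. Each relation among the elements of $S$ holds on the dense set $V$, and so holds on $\overline V$. Thus the action of $\Mod(\Si)$ on $V$ extends to an action on $\overline V$ by homeomorphisms.

Every outer automorphism of $\pi_1(Y)$ is induced by a homeomorphism of $Y$, by the Dehn--Nielsen--Baer theorem or by \cite{Wal}. So we may choose the homeomorphism $\overline V\cong Y\times D^{6g-6}$ to respect the identification $\pi_1(\overline V)=\pi_1(V)=\pi_1(Y)$. By Step 1, the resulting action splits $\Homeo^+(Y\times D^{6g-6})\to\Mod(\Si)$. For larger $n$, take the product with the trivial action on $D^{n-(6g-6)}$. This proves Theorem \ref{thm:A}. \qed

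\section{Proof of Theorem \ref{thm:B}}

Fix $M$ as in the statement, together with a splitting of $\pi_M$. Since $\dim M\ge2$, we may assume that $g\ge12$. Set
\[N=\lfloor g/2\rfloor-1\qquad\text{and}\qquad k=N-2.\]
We must show that $\dim M\ge k$.

\subsection{Step 1: lifting argument}

Let $\what M\to M$ be the cover with deck group $\Pi$. The lifts to $\what M$ of the homeomorphisms in the splitting form an extension of $\Mod(\Si)$ by $\Pi$, and conjugation on $\Pi$ identifies this extension with $\Mod(\Si,*)$. So $\Mod(\Si,*)$ acts on $\what M$, with $\Pi$ acting by deck transformations.

Choose $g'\in\{0,1\}$ with $g'\equiv g\pmod 2$, and present $\Si$ as a double branched cover of a surface $\Si'$ of genus $g'$. The number of branch points is $2g+2-4g'\ge4N+1$. Let $\alpha$ be the deck involution and take $*$ to be one of its fixed points, so that $\alpha\in\Mod(\Si,*)$. We choose the reference hyperbolic structure to be $\alpha$-invariant. Then $\alpha$ acts on $\HH$ as the rotation by $\pi$ about a lift $o$ of $*$.

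\begin{lemma}\label{lem:fixed}
The involution $\alpha$ fixes a point $z_0\in\what M$.
\end{lemma}

\begin{proof}
An involution of a contractible manifold has a fixed point. This settles the case $Y=\Si$. If $Y=X_{g,e}$, it suffices to lift $\alpha$ to an involution of the universal cover.

The lifts of $\Mod(\Si,*)$ to the universal cover form a central extension by $\Z$. Its class $c\in H^2(\Mod(\Si,*);\Z)$ restricts to $\pm e$ in $H^2(\Pi;\Z)=\Z$. The group $H^2(\Mod(\Si,*);\Z)$ is generated by the Euler class $E$ of the tangent plane at $*$ and the first Chern class $c_1$ of the Hodge bundle \cite{Har,AC}. These restrict to $2-2g$ and $0$ on $\Pi$. Since $4g-4$ divides $e$, we get $c=2aE+bc_1$ for some integers $a,b$.

Now restrict to $H^2(\langle\alpha\rangle;\Z)=\Z/2\Z$. The class $2aE$ vanishes there. So does $c_1$, because $\alpha$ acts on holomorphic $1$-forms with determinant $(-1)^{g-g'}=1$. Hence the extension splits over $\langle\alpha\rangle$.
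\end{proof}

\subsection{Step 2: a configuration of tori}

The group $\Mod(\Si,*)$ acts on geodesics and half-planes in $\HH$ through its action on $S^1$. If $S\subset\Si$ is an $\alpha$-invariant one-holed torus containing $*$, let $\wtil S\subset\HH$ be the convex hull of the limit set of $\pi_1(S,*)$. It is symmetric about $o$, so $o$ lies in its interior.

\begin{proposition}\label{prop:config}
For $1\le i\le N$ there are an $\alpha$-invariant one-holed torus $S_i$ containing $*$, a boundary geodesic $L_i$ of $\wtil S_i$, and classes $\psi_i\in\Mod(\Si)$ and $\phi_i\in\Mod(\Si,*)$ with the following properties. Let $H_i$ be the closed half-plane bounded by $L_i$ that does not contain $o$.
\begin{enumerate}[(a)]
\item The class $\psi_i$ is supported on $S_i$, is pseudo-Anosov there, and commutes with $\alpha$.
\item For $i\ne j$, the class $\phi_i$ commutes with $\phi_j$ and has a representative that is the identity on $S_j$.
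\item The subsurface $\phi_i(S_i)$ can be isotoped off $S_i$ in $\Si$, and $H_i\cup\phi_i\alpha H_i=\HH$.
\item For $i\ne j$, each of $L_i,\alpha L_i$ crosses each of $L_j,\alpha L_j$.
\end{enumerate}
\end{proposition}

\begin{proof}
In $\Si'$, take a small disk around the image of $*$. Attach to it $N$ pairwise disjoint disks, each along one boundary arc and each containing four other branch points. The preimage of the small disk is a disk $\Delta$, which we draw as a round disk with center $*$ that $\alpha$ rotates. The preimage of the $i$-th attached disk is a two-holed torus $A_i$. It meets $\Delta$ in two opposite arcs of $\partial\Delta$, one on each component of $\partial A_i$.

Pair off the four branch points of the $i$-th disk by two disjoint arcs. Their preimages are curves $a_i,a_i'$, which cut $A_i$ into two pairs of pants. An arc from the image of $*$ to an endpoint of the first arc lifts to a curve $b_i\subset\Delta\cup A_i$. We choose it so that $b_i$ meets $\Delta$ in a diameter, crosses $a_i$ once, and misses $a_i'$. Let $S_i$ be a thin $\alpha$-invariant neighborhood of $a_i\cup b_i$, and let $\psi_i$ be the product of the Dehn twist about $a_i$ and the inverse twist about $b_i$. Since $\alpha$ preserves both curves, (a) holds.

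Fix $i$, and draw the diameter $b_i\cap\Delta$ horizontally. Take a parallel chord slightly above it, with endpoints on $A_i$. In each pair of pants, join the endpoint of the chord to a fixed point of $a_i'$ by an arc disjoint from $b_i$. This produces a curve $b_i'$ that crosses $a_i'$ once, and $a_i'\cup b_i'$ is disjoint from $a_i\cup b_i$. We may assume that $S_i$ is disjoint from a thin neighborhood $S_i'$ of $a_i'\cup b_i'$.

We define a homeomorphism of $\Si$ supported in $\Delta\cup A_i$. On $\Delta$ it slides the diameter up to the chord, fixing $\partial\Delta\setminus A_i$. On $A_i$ it preserves each pair of pants, exchanges $a_i$ and $a_i'$, and takes $b_i\cap A_i$ to $b_i'\cap A_i$. Such a map exists because cutting either pair of pants along its arc of $b_i$, or along its arc of $b_i'$, leaves an annulus. By an isotopy that preserves $\Delta$, we can deform this homeomorphism to one supported in $A_i$. Let $\phi_i\in\Mod(\Si,*)$ be the class of the latter. Since $A_i$ is disjoint from $A_j$ and $S_j$ for $j\ne i$, we obtain (b). Also $\phi_i(S_i)$ is isotopic to $S_i'$ in $\Si$.

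Consider the lifts of $S_i$ and $S_i'$ that meet the lift of $\Delta$ at $o$. They are disjoint and cross this disk in horizontal bands, with the second band above the first. Let $L_i$ be the geodesic with the same endpoints as the boundary line along the top of the first band. Then $\alpha L_i$ corresponds to the bottom of the first band, and $\phi_i\alpha L_i$ corresponds to the bottom of the second. The plane is covered by the upper side of the top of the first band together with the lower side of the bottom of the second. The corresponding closed arcs at infinity therefore cover $S^1$, which gives (c).

For $i\ne j$, the union $S_i\cup S_j$ is a neighborhood of the chain $a_i,b_i,b_j,a_j$. This is a genus-two subsurface with one boundary component, so its fundamental group $\pi_1(S_i)*\pi_1(S_j)$ injects into $\Pi$. Hence the lifts of $S_i$ and $S_j$ through $o$ meet only in the square where their bands cross. Each side of one band thus extends to a line that crosses the line along each side of the other band exactly once. These lines cover closed curves, so their endpoints are linked. This gives (d).
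\end{proof}

\subsection{Step 3: shadowing argument}

In this step we transfer the configuration to $\what M$.

\begin{proposition}\label{prop:functions}
There are continuous functions $f_1,\ldots,f_k:\what M\to[-1,1]$ and $r:\what M\to[0,\infty)$ such that, for $1\le i,j\le k$,
\begin{enumerate}[(1)]
\item $f_i(z_0)=r(z_0)=0$;
\item $r\circ\phi_i=r$, and $f_j\circ\phi_i=f_j$ if $j\ne i$;
\item if $f_i(z)>-1$, then $f_i(\phi_iz)=1$;
\item the set $\{r\le\frac13\}$ is compact.
\end{enumerate}
\end{proposition}

\p{Dual trees} Let $\mu$ be a measured geodesic lamination on $\Si$ without closed leaves, and let $T_\mu$ be the metric completion of its dual $\R$-tree \cite{MoS}. There is a continuous $\Pi$-equivariant map $q_\mu:\HH\to T_\mu$ with dense image, and $d(q_\mu x,q_\mu y)$ is the transverse measure of the segment $[x,y]$. A geodesic $L$ that crosses no leaf is mapped to a point $q_\mu(L)$. Rescaling $\mu$ only rescales the metric. If $\mu$ and $\mu'$ are disjoint, there is an equivariant collapsing map $T_{\mu+\mu'}\to T_\mu$ that carries $q_{\mu+\mu'}$ to $q_\mu$.

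Each $\phi\in\Mod(\Si,*)$ induces an isometry $\phi_*:T_\mu\to T_{\phi\mu}$, which sends $q_\mu(L)$ to $q_{\phi\mu}(\phi L)$. These isometries extend the action of $\Pi$ and are compatible with composition, rescaling and collapsing. In particular, if $\phi\mu=\lambda^{-1}\mu$, then $\phi_*$ is a bijection of $T_\mu$ that multiplies distances by $\lambda$. The next lemma is the contraction argument of \cite{Fra,Fat}.

\begin{lemma}\label{lem:shadow}
Suppose that $\theta\in\Mod(\Si)$ satisfies $\theta\mu=\lambda^{-1}\mu$ with $\lambda>1$. There is a unique continuous map $h_{\theta,\mu}:\what M\to T_\mu$ that is equivariant under the preimage of $\langle\theta\rangle$ in $\Mod(\Si,*)$. For every $\phi\in\Mod(\Si,*)$,
\begin{equation}\label{eqn:natural}
h_{\phi\theta\phi^{-1},\phi\mu}\circ\phi=\phi_*\circ h_{\theta,\mu}.
\end{equation}
\end{lemma}

\begin{proof}
The set of continuous $\Pi$-equivariant maps $\what M\to T_\mu$ is nonempty, since we can compose $q_\mu$ with a lift of $M\to Y\to\Si$. The supremum metric on this set is finite because $M$ is compact, and it is complete. If $\tilde\theta\in\Mod(\Si,*)$ lifts $\theta$, then $h\mapsto\tilde\theta_*^{-1}\circ h\circ\tilde\theta$ is a contraction. Its unique fixed point is $h_{\theta,\mu}$. Equation \eqref{eqn:natural} follows from uniqueness.
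\end{proof}

By \eqref{eqn:natural}, the map $h_{\theta,\mu}$ is equivariant under every $\phi$ that commutes with $\theta$ in $\Mod(\Si)$ and preserves $\mu$ up to scale.

\begin{proof}[Proof of Proposition \ref{prop:functions}]
For $1\le i\le N$, let $\mu_i$ be the measured lamination filling $S_i$ with $\psi_i\mu_i=\lambda_i^{-1}\mu_i$ and $\lambda_i>1$. Write $T_i$, $q_i$ and $h_i$ for $T_{\mu_i}$, $q_{\mu_i}$ and $h_{\psi_i,\mu_i}$, and put
\[p_i=q_i(o),\qquad x_i^+=q_i(L_i),\qquad x_i^-=q_i(\alpha L_i).\]
The lines $L_i$ and $\alpha L_i$ are distinct boundary components of $\wtil S_i$, and $\mu_i$ fills $S_i$, so $x_i^+\ne x_i^-$. Scale $\mu_i$ so that $d(x_i^+,x_i^-)=2$. Define a $1$-Lipschitz function $F_i:T_i\to[-1,1]$ by
\[F_i(x)=\tfrac12\big(d(x,x_i^-)-d(x,x_i^+)\big).\]
A segment from $H_i$ to $\alpha L_i$ meets $L_i$, and transverse measure is additive along segments. This and the symmetric statement give
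\begin{equation}\label{eqn:halfplanes}
F_i\circ q_i=1\text{ on }H_i,\qquad F_i\circ q_i=-1\text{ on }\alpha H_i.
\end{equation}
We use the first $k$ indices to define the functions $f_i$ and the last two to define $r$:
\[f_i=F_i\circ h_i,\qquad r(z)=d\big(h_{N-1}(z),p_{N-1}\big)+d\big(h_N(z),p_N\big).\]

(1) By Proposition \ref{prop:config}(a), $\alpha$ preserves $\mu_i$ and $h_i$ is $\alpha$-equivariant. For $y\in\HH$ the segment $[y,\alpha y]$ has midpoint $o$. By density we get
\[d(x,\alpha_*x)=2\,d(x,p_i)\qquad\text{for all }x\in T_i.\]
So $p_i$ is the only fixed point of $\alpha_*$, and it is the midpoint of $x_i^+$ and $x_i^-$. Hence $h_i(z_0)=p_i$ and $F_i(p_i)=0$.

(2) Let $j\le N$ and $j\ne i$. By Proposition \ref{prop:config}(b), $\phi_i$ commutes with $\psi_j$ and preserves $\mu_j$, so $h_j$ is $\phi_i$-equivariant. Moreover $\phi_i$ fixes the limit set of $\pi_1(S_j,*)$ pointwise. The induced isometry of $T_j$ therefore fixes $x_j^+$ and $x_j^-$, and also their midpoint $p_j$. So it preserves $F_j$ and the distance to $p_j$.

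(3) Fix $i$ and omit it from the notation. Put $\psi'=\phi\psi\phi^{-1}$, $\mu'=\phi\mu$ and $h'=h_{\psi',\mu'}$. By Proposition \ref{prop:config}(c), $\psi$ and $\psi'$ have disjoint supports. Thus $\theta=\psi\psi'$ commutes with both of them, and it scales each of $\mu$, $\mu'$ and $\mu+\mu'$ by $\lambda^{-1}$. It follows that $h$ and $h'$ are equivariant under the lifts of $\theta$. The same is true of the compositions of $h_{\theta,\mu+\mu'}$ with the two collapsing maps. By the uniqueness in Lemma \ref{lem:shadow}, these compositions equal $h$ and $h'$. Consequently the image of
\[(h,h'):\what M\to T_\mu\times T_{\mu'}\]
lies in the closure of the image of $(q_\mu,q_{\mu'})$.

Let $F'=F\circ\phi_*^{-1}$. This is the function on $T_{\mu'}$ defined in the same way as $F$ from the lines $\phi L$ and $\phi\alpha L$. As in \eqref{eqn:halfplanes}, we have $F'\circ q_{\mu'}=-1$ on $\phi\alpha H$. Since $H\cup\phi\alpha H=\HH$, the image of $(q_\mu,q_{\mu'})$ lies in the closed set
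\[\{(x,x'):F(x)=1\text{ or }F'(x')=-1\}.\]
Hence the image of $(h,h')$ does too. Apply this at the point $\phi z$. By \eqref{eqn:natural} we have $F'(h'(\phi z))=f(z)$, so either $f(\phi z)=1$ or $f(z)=-1$.

(4) Give $T_{N-1}\times T_N$ the sum metric, and write $\mathbf p=(p_{N-1},p_N)$ and $\mathbf h=(h_{N-1},h_N)$. By Proposition \ref{prop:config}(d), the complement of the four half-planes $H_j,\alpha H_j$ with $j\in\{N-1,N\}$ is a bounded quadrilateral. It contains only finitely many points of the orbit $\Pi o$. Since $F_j$ is $1$-Lipschitz and vanishes at $p_j$, equation \eqref{eqn:halfplanes} shows that
\begin{equation}\label{eqn:discrete}
d(\gamma\mathbf p,\mathbf p)\ge1\quad\text{for all but finitely many }\gamma\in\Pi.
\end{equation}
Suppose that the closed set $\{r\le\frac13\}$ is not compact. Since $M$ is compact, this set then contains a sequence $\gamma_nw_n$ in which the $\gamma_n\in\Pi$ are distinct and the $w_n$ converge. We have $d(\mathbf h(w_n),\gamma_n^{-1}\mathbf p)\le\frac13$, so $d(\gamma_m^{-1}\mathbf p,\gamma_n^{-1}\mathbf p)<1$ for all large $m$ and $n$. Fixing $m$ and letting $n$ vary contradicts \eqref{eqn:discrete}.
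\end{proof}

\subsection{Step 4: conclusion}

We use singular homology with $\Z/2\Z$ coefficients, and we abbreviate $H_*(W,W\cap B)$ to $H_*(W,B)$. For $0\le j\le k$ and $0<t<\frac13$, define open subsets of $\what M$ by
\begin{align*}
W_j(t)&=\{r<t\text{ and }|f_i|<t\text{ for all }j<i\le k\},\\
B_j(t)&=\{|f_i|>1-t\text{ for some }i\le j\}.
\end{align*}

\begin{claim}\label{claim:finite}
If $t<t'$, then the map $H_j(W_{j+1}(t),B_j(t))\to H_j(W_{j+1}(t'),B_j(t'))$ has finite image.
\end{claim}

\begin{proof}
By Proposition \ref{prop:functions}(4), both members of the first pair have compact closure, and these closures lie in the corresponding members of the second pair. The manifold $\what M$ is a retract of an open subset of a Euclidean space. Between the closure of the first pair and the preimage of the second pair under the retraction, we can fit a pair of compact polyhedra. The map in the claim factors through the homology of this polyhedral pair, which is finite.
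\end{proof}

Fix numbers $0<t_0<t_1<\cdots<t_k<\frac13$.

\begin{claim}\label{claim:cycle}
For $0\le j\le k$, the homomorphism
\[(f_1,\ldots,f_j)_*:H_j(W_j(t_j),B_j(t_j))\to H_j(\R^j,\R^j\setminus0)=\Z/2\Z\]
is nonzero.
\end{claim}

\begin{proof}
For $j=0$ use the point $z_0$. Suppose that $j<k$ and that $\zeta$ is a relative $j$-cycle with nonzero image. Write $\phi=\phi_{j+1}$. By Proposition \ref{prop:functions}(2), $\phi$ preserves $W_{j+1}(t)$ and $B_j(t)$ for all $t$. So it permutes the finite image in Claim \ref{claim:finite}, taken with $t=t_j$ and $t'=t_{j+1}$. This image contains the class of $\zeta$. Hence there are an integer $n\ge1$ and a chain $\eta$ in $W_{j+1}(t_{j+1})$ such that
\[\partial\eta=\phi^n\zeta+\phi^{-n}\zeta+\beta,\]
where $\beta$ is a chain in $B_j(t_{j+1})$.

On $\zeta$ we have $|f_{j+1}|<1$. Proposition \ref{prop:functions}(3) and its contrapositive show that $f_{j+1}=1$ on $\phi^n\zeta$ and $f_{j+1}=-1$ on $\phi^{-n}\zeta$. Thus $\partial\eta$ lies in $B_{j+1}(t_{j+1})$, so $\eta$ is a relative cycle. Push it forward by $(f_1,\ldots,f_{j+1})$ and apply the boundary map
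\[H_{j+1}(\R^{j+1},\R^{j+1}\setminus0)\to H_j\big(\R^{j+1}\setminus0,(\R^j\setminus0)\times\R\big).\]
By excision, the target is a sum of two copies of $H_j(\R^j,\R^j\setminus0)$, one for each half of the last coordinate axis. The chain $\beta$ contributes nothing. Since $\phi$ preserves $f_1,\ldots,f_j$, the chains $\phi^n\zeta$ and $\phi^{-n}\zeta$ contribute the generators of the two summands. So $\eta$ has nonzero image, which completes the induction.
\end{proof}

Taking $j=k$ in Claim \ref{claim:cycle}, we obtain a pair of open subsets of $\what M$ with nonzero homology in degree $k$. The homology of a pair of open subsets of a manifold vanishes above the dimension of the manifold. Therefore $\dim M\ge k=\lfloor g/2\rfloor-3$. \qed

\end{document}
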